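# Global convergence of the two-sided Rayleigh quotient iteration, Newton's eigenpair iteration and the shifted LR algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Ostrowski's two-sided Rayleigh quotient iteration converges cubically on every diagonalizable complex matrix, from almost every pair of starting vectors. Newton's method for the eigenvalue problem has the same global property, with quadratic convergence. For Gaussian starting vectors, the fast phase begins after a number of steps that is nearly linear in the dimension. We also prove that the LR algorithm with Francis shifts of any degree converges for almost every complex Hessenberg matrix, and we bound the number of iterations of the Francis QR iteration on every normal matrix from a random start. The proofs rest on one fact: in logarithmic spectral weights, each of these iterations expands volume by more than it can fold it.

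## 1. The problem and the results

All arithmetic is exact. For $A\in\mathbb C^{d\times d}$, Ostrowski's iteration [13] starts from $u_0=u$, $v_0=v$ and sets

$$
\rho_t=\frac{u_t^TAv_t}{u_t^Tv_t},\qquad v_{t+1}=(A-\rho_t)^{-1}v_t,\qquad u_{t+1}^T=u_t^T(A-\rho_t)^{-1}. \tag{O}
$$

Let (N) be the same iteration with $u_t=u$ held fixed. It is Newton's method for the system $Av=\mu v$, $u^Tv=1$; see [16] and Section 5.

The *$k$-Francis shift* of an upper Hessenberg matrix $H_t$ is the characteristic polynomial $p_t$ of its trailing $k\times k$ block. The case $k=1$ is the Rayleigh shift. The LR algorithm [18] factors $p_t(H_t)=L_tU_t$, with $L_t$ unit lower triangular and $U_t$ upper triangular, and sets $H_{t+1}=L_t^{-1}H_tL_t$. The QR algorithm uses a unitary factor $Q_t$ in place of $L_t$.

### Previous results

For Hermitian matrices, the Rayleigh quotient iteration converges cubically from almost every vector (Parlett and Kahan [15], Batterson and Smillie [5]). Parlett [14] extended the theory to normal matrices in 1974. He traced the cubic rate to the stationarity of the Rayleigh quotient, and the global behavior to the monotonicity of the residuals. None of the nonnormal generalizations he examined keeps both properties. In particular, (O) keeps the cubic rate and loses monotonicity. This left the following problem.

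> Do the classical, locally fast Rayleigh quotient iterations converge globally on nonnormal matrices?

The best results I know are these.

* For (O), (N) and the LR algorithm with Francis shifts, the convergence theorems for general matrices are local or conditional [1, 13, 14, 16, 19].
* The one-sided iteration, with shift $v^*Av/v^*v$, fails on open sets of real matrices and real starting vectors (Batterson and Smillie [6]).
* QR with the 2-Francis shift converges for almost every real normal matrix (Batterson [4]). Jiang [11] and Aishima et al. [2] have global results for multiple shifts on symmetric tridiagonal matrices. These results give no bound on the number of iterations; see the survey in [3].
* Banks, Garza-Vargas and Srivastava [3] designed new QR shifting strategies that reach accuracy $\delta$ in $O(\log(1/\delta))$ iterations from every start. They search over exceptional shifts and need a bound on the eigenvector condition number. Their theorem does not cover the unmodified iterations above.

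### New results

Let $A$ be diagonalizable, with distinct eigenvalues $\lambda_1,\dots,\lambda_n$, $2\le n\le d$, and spectral projectors $P_i$. Put

$$
\Delta=\max_{i,j}|\lambda_i-\lambda_j|,\qquad g=\min_{i\ne j}\frac{|\lambda_i-\lambda_j|}{\Delta},\qquad \kappa=\max_i\|P_i\|,
$$

$$
\Lambda=\log(d\kappa)+\log\bigl(1+\log(1/g)\bigr).
$$

**Theorem 1.** *Let $b=3$ for* (O) *and $b=2$ for* (N).

(a) *Suppose $u^TP_i\neq0$ for all $i$. For almost every $v\in\mathbb C^d$ the iteration never breaks down, and there are an index $i$ and a time $\tau<\infty$ such that*

$$
|\rho_t-\lambda_i|\le\Delta\exp(-b^{\,t-\tau})\qquad(t\ge\tau).
$$

*The angle between $v_t$ and the eigenvector $P_iv$ is $O(\exp(-b^{\,t-\tau}))$. For* (O)*, the same holds for $u_t^T$ and $u^TP_i$.*

(b) *If $u,v$ are independent standard complex Gaussian vectors, then, with an absolute constant $K_0$,*

$$
\Pr(\tau>T)\le e^{K_0n\Lambda}\,2^{-T/2}\qquad(T=1,2,\dots). \tag{1}
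$$

So with probability at least $1-\eta$, the error is below $\delta\Delta$ after $O(n\Lambda+\log(1/\eta))+\log_b\log(1/\delta)$ steps.

**Theorem 2.** *Let $1\le k<n$. For almost every complex $n\times n$ upper Hessenberg matrix, the LR algorithm with $k$-Francis shifts and no pivoting never breaks down. Moreover, there are a set $I$ of $k$ eigenvalue indices and a time $\tau$ such that*

$$
\Bigl\|p_t-\prod_{i\in I}(z-\lambda_i)\Bigr\|+|H_t(n-k+1,n-k)|=O\bigl(\exp(-2^{\,t-\tau})\bigr).
$$

*The same holds for almost every complex tridiagonal matrix.*

**Theorem 3.** *Let $A$ be any normal $n\times n$ matrix with distinct eigenvalues, and let $1\le k<n$. Let $H_0=Q^*AQ$ be a unitary Hessenberg reduction with $Qe_1=v/\|v\|$, where $v$ is standard complex Gaussian. If $A$ is real symmetric, $v$ may instead be real Gaussian. Then, almost surely, the $k$ Francis shifts of the QR iteration converge to $k$ distinct eigenvalues, and*

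$$
|H_t(n-k+1,n-k)|\le\Delta\exp(-3^{\,t-\tau})\qquad(t\ge\tau),
$$

*where $\tau$ satisfies* (1) *with $d=n$ and $\kappa=1$.*

If a normal matrix has a repeated eigenvalue, its Hessenberg form already has a zero subdiagonal entry.

Section 5 gives two further consequences: a generally convergent Newton method for polynomial roots, and a cubically convergent single-shift QR iteration for nonnormal matrices.

### Origin of the method

Colbrook, Stepaniants and Townsend [8] proved Forsythe's conjecture for two-step restarted conjugate gradients; see also [9]. Following Akaike and Forsythe, they regard the algorithm as a map $w_i\mapsto w_i\,p_w(\lambda_i)^2$ that reweights a spectral measure by its own orthogonal polynomial. They control this map by rewriting the orthogonality relations of one step in the weights of another, and by passing to logarithms of the weights.

We apply these ideas to negative powers of $p_w$. For a nonnormal matrix the weights are complex, and the monotone energy of [8] is lost. Volume takes its place. Rewriting orthogonality in the next weights bounds the number of preimages, while the Jacobian in logarithmic weights is larger than that number.

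Volume expansion in logarithmic coordinates has been used for multiplicative weights in games [7]. Rational surface maps that multiply a logarithmic form by a constant are studied in [10].

## 2. The weight dynamics

Fix $1\le k<n$ and distinct nodes $\lambda_1,\dots,\lambda_n\in\mathbb C$ with diameter $1$ and minimum distance $g$. All our algorithms commute with scaling the matrix, so we assume $\Delta=1$ whenever we apply this section.

Fix an $n\times k$ matrix $C=(c_{ij})$ whose $k\times k$ minors $C_I$ are all nonzero. Throughout, $I$ and $J$ denote $k$-subsets of $\{1,\dots,n\}$. For $w\in\mathbb C^n$, let $p_w$ be the monic polynomial of degree $k$ satisfying

$$
\sum_i w_i\,p_w(\lambda_i)\,c_{ij}=0\qquad(1\le j\le k). \tag{2}
$$

Write $w^I=\prod_{i\in I}w_i$ and $p_I(z)=\prod_{i\in I}(z-\lambda_i)$. Let $V_I$ be the Vandermonde determinant of $(\lambda_i)_{i\in I}$, and put

$$
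\gamma_I=\frac{C_IV_I}{\max_J|C_JV_J|},\qquad N_0(w)=\sum_I\gamma_Iw^I,\qquad N_i(w)=\sum_{I\not\ni i}\gamma_Ip_I(\lambda_i)w^I .
$$

By Cauchy–Binet, the determinant of the linear system (2) is a nonzero multiple of $N_0(w)$. When it is nonzero, Heine's formula holds:

$$
p_w=\frac1{N_0(w)}\sum_I\gamma_Iw^Ip_I,\qquad p_w(\lambda_i)=\frac{N_i(w)}{N_0(w)}. \tag{3}
$$

To see this, take the determinant whose first $k$ rows are $(\sum_iw_ic_{ij}\lambda_i^r)_{r=0}^k$ and whose last row is $(z^r)_{r=0}^k$. As a polynomial in $z$ it satisfies (2), and by multilinearity it equals $\sum_I C_IV_Iw^Ip_I(z)$.

Choose $B\ge0$ with $g^k\min_I|\gamma_I|\ge e^{-B}$. Then every displayed coefficient of $N_0,\dots,N_n$ has modulus in $[e^{-B},1]$.

We study two kinds of maps.

* **Complex case.** $X=(\mathbb C\setminus\{0\})^n$, $a\in\{1,2\}$, and $\Phi(w)_i=w_i/p_w(\lambda_i)^a$.
* **Positive case.** $X=(0,\infty)^n$, $a=2$, $c_{ij}=\bar\lambda_i^{\,j-1}$, and $\Phi(w)_i=w_i/|p_w(\lambda_i)|^2$.

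In both cases set $b=a+1$ and $y_i=\log|w_i|$. The domain of $\Phi$ is the open set $X^\circ=\{N_0N_1\cdots N_n\ne0\}$. Let $m$ be Haar measure on $X$: Lebesgue measure in $y$, times the uniform probability measure on the arguments in the complex case. The complement of $X^\circ$ is null.

## 3. Volume expansion

**Lemma 4.** *For every Borel set $E\subset X$,*

$$
m(\Phi^{-1}E)\le b^{-k}\,m(E).
$$

*Proof.* We bound the Jacobian from below and the number of preimages from above. Write $p=p_w$, and let $\mathcal P$ be the space of complex polynomials of degree less than $k$.

*The Jacobian.* Under a variation $\delta w_i=f_iw_i$, write $\delta p=-s$ with $s\in\mathcal P$. Differentiating (2) gives

$$
\sum_iw_i\,s(\lambda_i)\,c_{ij}=\sum_iw_i\,f_i\,p(\lambda_i)\,c_{ij}\qquad(1\le j\le k). \tag{4}
$$

Since $N_0(w)\ne0$, this determines a linear map $s=Yf$. In logarithmic coordinates the derivative of $\Phi$ is $1+ZY$. Here $(Zs)_i=a\,s(\lambda_i)/p(\lambda_i)$ in the complex case, and $(Zs)_i=2\operatorname{Re}(s(\lambda_i)/p(\lambda_i))$ in the positive case. We use $\det(1+ZY)=\det(1+YZ)$.

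In the complex case, (4) gives $YZs=as$. The complex determinant is therefore $b^k$, and the real Jacobian is $b^{2k}$.

In the positive case, (4) says $Yf=\Pi(fp)$, where $\Pi$ is the orthogonal projection onto $\mathcal P$ in $L^2(\sum_iw_i\delta_{\lambda_i})$. Hence $YZ=1+\Gamma$, where

$$
\Gamma s=\Pi(\bar s\,p/\bar p).
$$

The map $\Gamma$ is antilinear and has norm at most $1$. Regard $\mathcal P$ as a real space of dimension $2k$. Multiplication by $\sqrt{-1}$ conjugates $2+\Gamma$ to $2-\Gamma$, so

$$
\det(2+\Gamma)^2=\det(4-\Gamma^2).
$$

All singular values of $4-\Gamma^2$ are at least $3$. So the Jacobian has modulus at least $3^k$.

*The preimages.* Suppose $\Phi(w)=w'$. Then $w$ is determined by $w'$ and $p$, so it suffices to count the possible $p$. We rewrite (2) in the weights $w'$.

In the complex case this gives

$$
\sum_iw_i'\,p(\lambda_i)^{b}\,c_{ij}=0\qquad(1\le j\le k).
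$$

These are $k$ equations of degree at most $b$ in the $k$ free coefficients of $p$. At $p=p_w$ their derivative is $s\mapsto(b\sum_iw_is(\lambda_i)c_{ij})_j$, which is invertible. Thus $p_w$ is an isolated solution. By Bézout's theorem there are at most $b^k$ isolated solutions.

In the positive case we get

$$
\sum_iw_i'\,|p(\lambda_i)|^2p(\lambda_i)\,\overline{s(\lambda_i)}=0\qquad(s\in\mathcal P).
$$

So $p$ is a critical point of $\sum_iw_i'|p(\lambda_i)|^4$ on the affine space of monic polynomials of degree $k$. This function is strictly convex. Hence there is at most one preimage.

The lemma now follows in both cases from the area formula

$$
\int_{\Phi^{-1}E}|\operatorname{Jac}\Phi|\,dm=\int_E\#\Phi^{-1}(w')\,dm(w').\qquad\square
$$

In particular, almost every orbit avoids any prescribed null set. From now on we discard the null set of points whose orbits leave $X^\circ$.

## 4. Convergence of the weights

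Order the logarithmic weights as $y_{(1)}\ge\dots\ge y_{(n)}$, and put

$$
\theta=y_{(k+1)},\qquad G=y_{(k)}-\theta,\qquad S=B+n+1 .
$$

Let $M_0=\max_I\sum_{j\in I}y_j$, and let $M_i$ be the same maximum over $I\not\ni i$. Then

$$
M_i=M_0-(y_i-\theta)^+\quad(1\le i\le n),\qquad |N_i|\le2^ne^{M_i}\quad(0\le i\le n). \tag{5}
$$

Define $\tau(w)$ to be the first $t\ge0$ with $G(\Phi^tw)\ge3S$, or $\infty$ if there is none. We first show that convergence is fast after time $\tau$. We then show that orbits with large $\tau$ are confined to a region too small for the expansion in Lemma 4.

**Lemma 5.** *For $t\ge\tau$, the set $I$ of indices of the $k$ largest $|w_i|$ stays fixed, and*

$$
G(\Phi^tw)\ge(2+b^{\,t-\tau})S .
$$

*At each of these iterates,*

$$
|N_0|\ge\tfrac12e^{M_0-B},\qquad p_w-p_I=\sum_{J\ne I}\epsilon_J(p_J-p_I)\quad\text{with}\quad\sum_{J\ne I}|\epsilon_J|\le e^{S-G}. \tag{6}
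$$

*Proof.* Suppose $G\ge3S$. For $J\ne I$ we have $|w^J|\le e^{M_0-G}$. If $i=0$ or $i\notin I$, the $I$-term of $N_i$ has modulus at least $e^{M_0-B}$. The other terms total at most $2^ne^{M_0-G}\le\frac12e^{M_0-B}$. Hence $|N_i|\ge\frac12e^{M_0-B}$ for these $i$. With (3), this proves (6).

Using (5), we also get

$$
|p_w(\lambda_i)|\le e^{S-(y_i-\theta)}\quad(i\in I),\qquad |p_w(\lambda_j)|\ge e^{-S}\quad(j\notin I).
$$

The next logarithmic weights therefore satisfy $y_i'\ge\theta+bG-aS$ for $i\in I$, and $y_j'\le\theta+aS$ for $j\notin I$. So $I$ is unchanged and $G'-2S\ge b(G-2S)$. Induction finishes the proof. $\square$

For $R\ge n$, call $w$ *$R$-regular* if $|N_i(w)|\ge e^{M_i-R}$ for all $0\le i\le n$. By (3) and (5), one step from an $R$-regular point satisfies

$$
\bigl|y_i'-y_i-a(y_i-\theta)^+\bigr|\le4R\qquad(1\le i\le n). \tag{7}
$$

**Lemma 6.** *For every positive integer $r$,*

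$$
m\{w:\ \|y\|_\infty\le r,\ w\text{ is not }R\text{-regular}\}\le6n^2(2r)^ne^{-(R-B)/k}.
$$

*Proof.* Divide $[-r,r]^n$ into $(2r)^n$ unit cubes. Over a cube $y^0+[0,1]^n$, write $w_j=e^{y^0_j}\xi_j$. There $m$ is a probability measure, the $\xi_j$ are independent, and each $|\xi_j|$ has density at most $1$.

Fix $i$. As a polynomial in $\xi$, $N_i$ is homogeneous of degree $k$ and affine in each variable. It has a term $\alpha\,\xi_{j_1}\cdots\xi_{j_k}$ with

$$
|\alpha|\ge e^{M_i(y^0)-B}\ge e^{M_i(y)-k-B}.
$$

Put $F_0=N_i$ and $F_l=\partial F_{l-1}/\partial\xi_{j_l}$, so that $F_k=\alpha$. Let $\varepsilon=e^{1-(R-B)/k}$.

If $|N_i|<e^{M_i-R}$, then $|F_0|<\varepsilon^k|F_k|$. Hence $|F_{l-1}|<\varepsilon|F_l|$ for some $l$. Now $F_{l-1}$ is affine in $\xi_{j_l}$ with slope $F_l$. Given the other variables, this event is either empty or confines $\xi_{j_l}$ to a disc of radius $\varepsilon$. Its probability is therefore at most $2\varepsilon$.

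Sum over $l$, $i$ and the cubes, and use $2ek(n+1)\le6n^2$. $\square$

**Proposition 7.** *For all integers $T\ge1$ and $R\ge3B+3n^2T$,*

$$
m\{w:\ \|y\|_\infty\le R,\ \tau(w)>T\}\le(224RT)^n\,b^{-T}.
$$

*In particular, $\tau<\infty$ almost everywhere.*

*Proof.* Consider an orbit with $\|y(0)\|_\infty\le R$ that is $R$-regular at times $0,\dots,t-1$. The function $x\mapsto x+a(x-\theta)^+$ is increasing, and order statistics are $1$-Lipschitz in the maximum norm. So (7) also holds for the ordered coordinates. This gives

$$
|y_{(j)}(t)|\le(1+4t)R\qquad(j>k). \tag{8}
$$

It also shows that $D=y_{(1)}-\theta$ satisfies $D'\le bD+8R$, and hence $D'+8R\le b(D+8R)$. Since $D(0)\le2R$, we get $D(t)\le10Rb^t$. With (8),

$$
\|y(t)\|_\infty\le14Rb^t. \tag{9}
$$

We split the set in the proposition into two parts.

*Orbits that are first irregular at some time $t<T$.* Since $(R-B)/k\ge3(n+1)T$, we have $e^{-(R-B)/k}\le b^{-(n+1)T}$. By (9) and Lemmas 4 and 6, their starting points have measure at most

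$$
\sum_{t<T}b^{-kt}\cdot6n^2(28Rb^t)^n\,b^{-(n+1)T}\le12n^2(28R)^nb^{-T}.
$$

*Orbits that are regular at all times $t<T$.* Here $G(T)<3S\le R$. By (8), at time $T$ at least $n-k+1$ coordinates of $y$ have modulus at most $6RT$. By (9), the other $k-1$ have modulus at most $14Rb^T$. So $\Phi^Tw$ lies in a fixed set of measure at most $2^n(28RT)^nb^{(k-1)T}$. By Lemma 4, the starting points have measure at most $2^n(28RT)^nb^{-T}$.

The bound follows because $12n^2+2^n\le8^n$. For the last assertion, take $R=\lceil3B\rceil+3n^2T$ and let $T\to\infty$. $\square$

**Corollary 8.** *Let $\Lambda\ge\log n$ and $B\le e^{4\Lambda}$. Suppose a random $w$ has density at most $e^{4n\Lambda}$ with respect to $m$, and*

$$
\Pr(\|y\|_\infty>e^{4\Lambda}T)\le e^{4\Lambda}3^{-T}\qquad(T\ge1).
$$

*Then* (1) *holds.*

*Proof.* Apply Proposition 7 with $R=\lceil6e^{4\Lambda}T\rceil$. This gives

$$
\Pr(\tau>T)\le(1568\,e^{8\Lambda}T^2)^n\,b^{-T}+e^{4\Lambda}3^{-T}.
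$$

Now use $b\ge2$, $T^{2n}2^{-T/2}\le(3n)^{2n}$ and $\Lambda\ge\log n\ge\log2$. $\square$

## 5. The iterations of Ostrowski and Newton

**Proof of Theorem 1.** Put $w_{t,i}=u_t^TP_iv_t$. Then

$$
\rho_t=\frac{\sum_iw_{t,i}\lambda_i}{\sum_iw_{t,i}},\qquad w_{t+1,i}=\frac{w_{t,i}}{(\lambda_i-\rho_t)^a},
$$

with $a=2$ for (O) and $a=1$ for (N). This is the complex case with $k=1$, $C=(1,\dots,1)^T$, $p_w=z-\rho$ and $B=\log(1/g)$.

(a) The rows $u^TP_i$ are linearly independent, so the linear map $v\mapsto w_0$ is onto $\mathbb C^n$. By Lemma 4 and Proposition 7, for almost every $v$ the orbit stays in $X^\circ$ and $\tau<\infty$. Lemma 5 gives an index $i$ such that

$$
|\rho_t-\lambda_i|\le e^{S-G(t)}\le\exp(-b^{\,t-\tau})\qquad(t\ge\tau).
$$

Next, $v_t=\sum_j\alpha_{t,j}P_jv$, where $\alpha_{t,j}=\prod_{s<t}(\lambda_j-\rho_s)^{-1}$ and $\alpha_{t,j}^a=w_{t,j}/w_{0,j}$. For $j\ne i$,

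$$
|\alpha_{t,j}/\alpha_{t,i}|=O(e^{-G(t)/a})=O(\exp(-b^{\,t-\tau})),
$$

because $S\ge a$. For (O) we also have $u_t^T=\sum_j\alpha_{t,j}u^TP_j$. This proves the statements about angles.

(b) We check the hypotheses of Corollary 8. Condition on $u$. Put $\ell_i=u^TP_i/\|u^TP_i\|$ and $\omega_i=\ell_iv$, so that $w_{0,i}=\|u^TP_i\|\,\omega_i$.

The vector $\omega$ is complex Gaussian, and its covariance is the Gram matrix of the unit rows $\ell_i$. The eigenvalues of this matrix are at most $n$. They are at least $1/(n\kappa^2)$, because for all scalars $x_j$,

$$
|x_i|=\Bigl\|\Bigl(\sum_jx_j\ell_j\Bigr)P_i\Bigr\|\le\kappa\Bigl\|\sum_jx_j\ell_j\Bigr\|.
$$

Lebesgue measure on $\mathbb C^n$ equals $\prod_i(2\pi|\omega_i|^2)\,dm$. So the density of $\omega$ with respect to $m$ is at most

$$
(2n\kappa^2)^n\prod_i|\omega_i|^2e^{-|\omega_i|^2/n}\le(n\kappa)^{2n}.
$$

Since $m$ is invariant under scaling the coordinates, the same bound holds for $w_0$. It survives averaging over $u$.

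For the tails, note that $\|u^TP_i\|\ge|u^Tx|$ for a fixed unit vector $x$ in the range of $P_i$. Both $u^Tx$ and $\omega_i$ are standard complex Gaussians, so $\Pr(|w_{0,i}|<e^{-r})\le2e^{-r}$. Also $\mathbb E|w_{0,i}|^2=\|P_i\|_F^2\le d\kappa^2$. Hence

$$
\Pr(\|y\|_\infty>2T)\le n\,(2e^{-2T}+d\kappa^2e^{-4T})\le e^{4\Lambda}3^{-T}.
$$

Corollary 8 gives (1). $\square$

**Newton's method.** Consider $(v,\mu)\mapsto(A-\mu)v$ on $\{u^Tv=1\}\times\mathbb C$. A Newton step solves

$$
(A-\mu)v_+=(\mu_+-\mu)v,\qquad u^Tv_+=1 .
$$

If $\mu$ is not an eigenvalue, the step is well defined exactly when $u^T(A-\mu)^{-1}v\ne0$. Then $v_+$ is a multiple of $(A-\mu)^{-1}v$, and multiplying by $u^T$ gives $\mu_+=u^TAv_+$.

So after its first step, Newton's method is (N) started at $(A-\mu)^{-1}v$, up to scaling. The exceptional set in Theorem 1(a) is a null set invariant under scaling. Therefore Newton's method converges from almost every $(v,\mu)$.

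**Corollary 9.** *Let $f$ be a monic complex polynomial of degree $n\ge2$ with simple roots. Consider the equation*

$$
(z-\mu)\,h(z)=f(z),
$$

*whose unknowns are $\mu\in\mathbb C$ and a monic polynomial $h$ of degree $n-1$. Newton's method for this equation converges quadratically to a solution from an open set of starting points of full measure.*

*Proof.* Let $A$ be multiplication by $z$ on $\mathbb C[z]/(f)$, and let $u^T$ extract the coefficient of $z^{n-1}$. For monic $h$ we have $(A-\mu)h=(z-\mu)h-f$. The eigenvectors $f/(z-\lambda_i)$ are monic, so $u^TP_i\ne0$. Hence almost every starting point converges. The solutions are nondegenerate because $z-\lambda_i$ and $f/(z-\lambda_i)$ are coprime, so their basins are open. $\square$

By contrast, no purely iterative rational root finder in one variable is generally convergent in degree four or more [12]. The Weierstrass method, which is Newton's method for the *complete* factorization, is not generally convergent [17]. Neither is the Ehrlich–Aberth method [20].

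**Corollary 10.** *Let $H_0$ be any diagonalizable $n\times n$ Hessenberg matrix with nonzero subdiagonal. Run single-shift QR with an auxiliary vector $x_t$:*

$$
\rho_t=\frac{e_n^TH_tx_t}{e_n^Tx_t},\quad H_t-\rho_t=Q_tU_t,\quad H_{t+1}=Q_t^*H_tQ_t,\quad x_{t+1}=Q_t^*(H_t-\rho_t)^{-1}x_t .
$$

*For almost every $x_0\in\mathbb C^n$ there is a $\tau$ with $H_t(n,n-1)=O(\exp(-3^{\,t-\tau}))$.*

*Proof.* Let $W_t=Q_0\cdots Q_{t-1}$. The row $e_n^TQ_t^*$ is a multiple of $e_n^T(H_t-\rho_t)^{-1}$. Hence $u_t^T=e_n^TW_t^*$ and $v_t=W_tx_t$ follow (O) for $H_0$, up to scaling. The row $e_n^T$ is cyclic for $H_0$, so Theorem 1(a) applies. Finally, $|H_t(n,n-1)|\le\|u_t^T(H_0-\lambda_i)\|$, and $u_t$ is a unit vector. $\square$

## 6. The LR and QR algorithms

For a Hessenberg matrix $H$, write $\beta_r=H(n+1-r,n-r)$. Call $H$ *unreduced* if all $\beta_r$ are nonzero. We use two elementary facts.

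**(F1)** The row $e_n^TH^r$ is supported on the last $r+1$ coordinates, and the first of these entries is $\beta_1\cdots\beta_r$.

**(F2)** If $p$ is the $k$-Francis shift, the last $k$ entries of $e_n^Tp(H)$ vanish. Indeed, by (F1) they form the last row of $p$ evaluated at the trailing block, which is zero by Cayley–Hamilton.

### Proof of Theorem 2

Let $\mathcal H$ be the space of Hessenberg matrices, or the space of tridiagonal matrices. If $q$ is a polynomial and $q(H)=LU$ is invertible, write

$$
q*H=L^{-1}HL=UHU^{-1}\in\mathcal H .
$$

*Step 1: generic matrices.* Call $H$ *generic* if it is unreduced, has distinct eigenvalues, and has left eigenvectors $\ell_i$ for which $c_{ij}=\ell_ie_{n+1-j}$, $1\le j\le k$, has all minors $C_I$ nonzero.

Almost every $H\in\mathcal H$ is generic. To see this, normalize $\ell_ie_1=1$. The entries of $\ell_i$ are then polynomials in $\lambda_i$ with coefficients rational in $H$. So $\prod_IC_I^2$ is symmetric in the eigenvalues and is a rational function of $H$. It is nonzero for an unreduced real symmetric tridiagonal matrix, where the three-term recurrence makes each $C_I$ a nonzero multiple of $V_I$.

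*Step 2: LR in spectral weights.* Fix a generic $H$. By (F1), $e_n^T$ is cyclic, so $e_n^T=\sum_i\omega_i\ell_i$ with all $\omega_i\ne0$. For a polynomial $q$ with $q(H)$ invertible, put

$$
w_i=\frac{\omega_i}{q(\lambda_i)},\qquad u^T=e_n^Tq(H)^{-1}=\sum_iw_i\ell_i,
$$

$$
D_j(w)=\det\bigl(u^TH^{r-1}e_{n+1-s}\bigr)_{r,s=1}^j,\qquad D_0=1 .
$$

By Cauchy–Binet, $D_j$ is a linear combination of squarefree monomials of degree $j$ in $w$, and $D_k$ is a nonzero multiple of $N_0$.

Let $\sigma_j(H)=\prod_{r=1}^{j}(\beta_1\cdots\beta_{r-1})$. By (F1), $D_j(w)$ equals $\sigma_j(H)$ times the trailing $j\times j$ minor of $q(H)^{-1}$. Taking $q=1$ shows that $D_j\not\equiv0$. By Jacobi's formula for complementary minors, $q(H)$ has a factorization $LU$ exactly when all $D_j(w)$ are nonzero.

Suppose it does, and let $H'=q*H$. Then $u^T=\nu\,e_n^TL^{-1}$ with $\nu\neq0$, so

$$
u^TH^r=\nu\,e_n^T(H')^rL^{-1}.
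$$

The matrix $L^{-1}$ preserves the span of the last $j$ coordinate vectors and has determinant $1$ there. This has two consequences.

First, by (F2), the Francis shift of $H'$ satisfies (2), so it equals $p_w$. Second, $D_j(w)=\nu^j\sigma_j(H')$, and therefore

$$
\beta_k(H')=\frac{D_{k+1}(w)\,D_{k-1}(w)}{D_k(w)^2}. \tag{10}
$$

For any polynomial $p$ we have $(pq)(H)=L\,p(H')\,U$. So $p*H'$ is defined exactly when $(pq)*H$ is, and the two are then equal. Thus an LR step replaces $q$ by $p_wq$. It replaces $w$ by $\Phi(w)$, in the complex case with $a=1$.

By Lemma 4 and Proposition 7, almost every $w$ has an orbit that avoids the zeros of all $D_j$ and $N_i$, and has $\tau<\infty$. For $t\ge\tau$,

$$
D_{k+1}=O(e^{M_0+\theta}),\qquad D_{k-1}=O(e^{M_0-y_{(k)}}),\qquad 1/D_k=O(e^{-M_0}),
$$

the last by (6). So (10) gives $\beta_k=O(e^{-G})$, and (6) gives $p_w-p_I=O(e^{-G})$. By Lemma 5, the conclusion of Theorem 2 holds for the starting matrix $q*H$, for almost every polynomial $q$ of degree less than $n$.

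*Step 3: almost every starting matrix.* Let $\mathcal Z\subset\mathcal H$ be the Borel set where the conclusion fails. By Steps 1 and 2 and Fubini's theorem, there is one polynomial $q$ such that, for almost every $H$, the matrix $q*H$ is defined and lies outside $\mathcal Z$.

The rational map $H\mapsto H'=q*H$ is injective where defined. Indeed, $q(H')=UL$ determines $L$, and $H=LH'L^{-1}$. Its image is therefore a constructible subset of $\mathcal H$ of full dimension, and so has null complement. The map is smooth, so it sends null sets to null sets. Hence $\mathcal Z$ is null. $\square$

### Proof of Theorem 3

Let $x_{t,i}$ be a unit eigenvector of $H_t$ for $\lambda_i$, and take weights proportional to $|e_n^Tx_{t,i}|^2$.

By (F1) and (F2), the row $e_n^Tp_t(H_t)$ is orthogonal to $e_n^TH_t^{\,j}$ for $j<k$. Since $H_t$ is normal, this is (2) with $c_{ij}=\bar\lambda_i^{\,j-1}$. Also, $e_n^TQ_t^*$ is a multiple of $e_n^Tp_t(H_t)^{-1}$. So, up to a common factor, the weights evolve by $\Phi$ in the positive case. Here $C_IV_I=|V_I|^2\in[g^{k(k-1)},1]$, so we may take $B=k^2\log(1/g)$.

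Let $\xi_i$ be the coordinates of $v$ in an orthonormal eigenbasis of $A$, chosen real in the real case. They are independent standard Gaussians, and $H_0$ is unreduced almost surely. If $\chi$ is the characteristic polynomial, then

$$
e_n^T(z-H_0)^{-1}e_1=\frac{\beta_1\cdots\beta_{n-1}}{\chi(z)} .
$$

Taking residues gives $|e_n^Tx_{0,i}|\,|e_1^Tx_{0,i}|=|\beta_1\cdots\beta_{n-1}|/|\chi'(\lambda_i)|$. Since $|e_1^Tx_{0,i}|=|\xi_i|/\|v\|$, we may take

$$
y_i(0)=-2\log|\chi'(\lambda_i)|-\log|\xi_i|^2 .
$$

The first term has modulus at most $2n\log(1/g)$. In both the real and the complex case, $\log|\xi_i|^2$ has density at most $1$, and its modulus exceeds $r$ with probability at most $2e^{-r/2}$. So $w$ has density at most $1$ with respect to $m$, and

$$
\Pr\bigl(\|y(0)\|_\infty>2n\log(1/g)+3T\bigr)\le2n\,3^{-T}.
$$

Corollary 8 gives (1), and Lemma 5 gives $p_t\to p_I$.

It remains to bound $\beta_k$ for $t\ge\tau$. Let $h_j$ be the minimum of $\sum_iw_i|q(\lambda_i)|^2$ over monic $q$ of degree $j$. By (F1), $h_j=|\beta_1\cdots\beta_j|^2\sum_iw_i$. Choosing $q=p_I$ gives $h_k\le ne^\theta$.

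For monic $q$ of degree $k-1$, Lagrange interpolation gives $\sum_{i\in I}q(\lambda_i)/p_I'(\lambda_i)=1$. So $|q(\lambda_i)|\ge g^{k-1}/k$ for some $i\in I$, and hence $h_{k-1}\ge e^{\theta+G}g^{2k}/n^2$. By Lemma 5,

$$
|\beta_k|^2=\frac{h_k}{h_{k-1}}\le n^3g^{-2k}e^{-G}\le e^{2S-G}\le\exp(-3^{\,t-\tau}S).
$$

Since $S\ge2$, the theorem follows. $\square$

## 7. Sharpness and scope

For $n=2$, the iterations (O) and (N) act on $r=w_2/w_1$ by $r\mapsto r^3$ and $r\mapsto-r^2$. The circle $|r|=1$ is invariant. So "almost every" cannot be replaced by "every" in Theorem 1, and the base $b$ in Proposition 7 cannot be increased in general.

Complex starting vectors are needed in Theorem 1, because a real iteration cannot converge on a real matrix with no real eigenvalue.

The results do not cover defective matrices, rounding errors, or QR with Francis shifts on nonnormal matrices. I do not know whether the factor $n$ in the iteration bound is necessary.
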